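# Convex Polyhedra of Polynomial Resolution Based on Rectangulations

Claude

*Autonomous unpublished manuscript*

## 1. Abstract

We prove that every 3-polytope with $n$ vertices has a realization of diameter one in which each vertex has distance at least $n^{-C}$ from the plane of each facet not containing it. Here $C$ is an absolute constant. The realization comes from a Tutte drawing with polynomially bounded weights, which we read off from a recursively rearranged tiling of a square by rectangles.

As a consequence, a 3-polytope fits on an integer grid of polynomial size whenever each vertex lies on at most three non-triangular facets. This includes all simple and all simplicial 3-polytopes, and proves a conjecture of Pak and Wilson.

## 2. Introduction

By Steinitz's theorem, every 3-connected planar graph is the graph of a convex polytope. The quantitative Steinitz problem asks whether integer coordinates of polynomial size suffice [21, Problem 4.16]. The best published general bound is $O(2^{7.21n})$ [3, 16]. Polynomial bounds are known for stacked polytopes [7] and their duals [10], and Pak and Wilson [15] conjectured one for all simplicial 3-polytopes.

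The problem has a metric part and an arithmetic part. The metric part asks whether a combinatorial type can force superpolynomially small features, even when real coordinates are allowed. Eades and Garvan [8] showed that Tutte's method with unit weights produces exponentially small distances. Chrobak, Goodrich and Tamassia [6] used flows to choose weights that prescribe one coordinate of the drawing, see also [5]. Schulz [18] obtained well separated vertices for every 3-polytope in this way. These methods do not control the other coordinates, so faces may be exponentially thin.

We settle the metric part for all 3-polytopes. As in [2], we encode weights by a tiling with rectangles. Differences of slopes in the Tutte drawing then behave like masses, which each segment of the tiling passes on to its two ends. We rearrange the tiling in $O(\log n)$ rounds so that every corner receives mass, with an average loss of only a constant factor per round.

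A sieve then settles the arithmetic part for polytopes with at most three non-triangular facets at each vertex. For the remaining polytopes we do not settle the question of integer coordinates.

## 3. Rectangulations

### 3.1. Preliminaries

A *rectangulation* is a tiling of a square by finitely many axis-parallel rectangles, no four of which share a point. We use coordinates $(x,q)$. A *segment* is a maximal line segment in the union of the tile boundaries. It is *inner* if it is not a side of the square, and its *position* is its constant coordinate.

Each end of an inner segment $i$ lies in the relative interior of a perpendicular segment $k$. We call this point a *junction* and write $i\to k$. We say that $i$ *reaches* $k$ if there is a chain $i\to\dots\to k$, possibly of length zero.

Every rectangulation has an associated plane multigraph. Its vertices are the vertical segments, its edges are the tiles, and its inner faces are the inner horizontal segments. Directing the edges from left to right gives a *bipolar orientation*: it is acyclic, the left side $a$ is its only source, and the right side $b$ is its only sink. The classical facts that we need are stated in Appendix C.

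**Definition 1.** Two rectangulations of a square are *equivalent* if there are bijections between their tiles, their vertical segments and their horizontal segments which fix the four sides, preserve the incidences between tiles and segments, and preserve the order of the tiles along each side.

Different bipolar orientations of the same plane graph, with the same poles $a,b$, give equivalent rectangulations. Equivalence is also compatible with the eight symmetries of the square.

**Definition 2.** A rectangulation of $[0,1]^2$ is *diagonal* if every inner segment crosses the line $x=q$.

By Theorem 27, every rectangulation is equivalent to a diagonal one. The diagonal orders its inner segments linearly. Applying one increasing homeomorphism to both coordinates, we can give them any positions compatible with this order.

**Lemma 3.** *Let $i\to k$ be a junction of inner segments in a diagonal rectangulation, and let $j$ lie weakly between $i$ and $k$ in the diagonal order. Start at $j$ and repeatedly follow the end lying on the same side of the diagonal as this junction. The resulting chain of inner segments arrives at $k$.*

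*Proof.* The diagonal, $i$ and $k$ bound a triangle. A segment strictly between $i$ and $k$ enters this triangle and cannot cross $i$ or $k$. It therefore ends on a segment weakly between them. The chain moves monotonically in both coordinates, so it eventually arrives at $i$ or $k$. From $i$ it continues to $k$. ∎

### 3.2. Masses

Let $G$ be a 3-connected plane graph with $n$ vertices and outer triangle $a,b,o$. A *rectangulation of $G$* is a rectangulation of $[0,1]^2$ whose graph is $G$, with lower boundary $ab$ and upper boundary $aob$. Such rectangulations exist by Theorem 27, and they are closed under equivalence.

**Lemma and Definition 4.** *In a rectangulation of $G$, let $x_v$ be the position of the vertex $v$, and let $w_e,h_e$ be the width and height of the tile $e$. Consider the Tutte drawing with weights $\omega_e=h_e/w_e$ and outer vertices*
$$a=(0,0),\qquad b=(1,0),\qquad o=(x_o,1).$$
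*Then every vertex $v$ has first coordinate $x_v$.*

*Write $s_e$ for the slope of $e$ in this drawing. The* mass *of a junction is $|s_e-s_{e'}|$, where $e,e'$ are the two tiles with a corner there.*

*Proof.* The tiles on the two sides of an inner vertical segment have the same total height. This is the equilibrium equation for the first coordinate, and its solution is unique. ∎

Apart from the upper end of $o$, the junctions correspond to the corners of the inner faces. Indeed, a face ends on its leftmost and rightmost vertices, and its other vertices end on it. The masses are positive because the faces are strictly convex. The two edges at a corner of mass $\mu$ span a triangle of area
$$\tfrac12 w_ew_{e'}\mu. \tag{1}$$

**Lemma 5 (Lever rule).** *Let $k\ne o$ be an inner segment, identified with an interval $[\alpha,\beta]$. Suppose that the junctions $i\to k$ lie at points $t_i$ and have masses $\mu_i$. Then the masses at the ends of $k$ are*
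$$\mu_\alpha=\sum_i\mu_i\frac{\beta-t_i}{\beta-\alpha},\qquad \mu_\beta=\sum_i\mu_i\frac{t_i-\alpha}{\beta-\alpha}.$$
*The lower end of $o$ has mass at least $4$.*

*Proof.* Define a step function $J$ along $k$. For horizontal $k$, take the slope of the edge whose tile is above $k$ minus that of the edge whose tile is below. For vertical $k$, take left minus right.

The upper boundary of a face is concave and its lower boundary is convex. At a vertex, the slopes of the left edges decrease from bottom to top, and those of the right edges increase. So in both cases $J$ drops by $\mu_i$ at $t_i$.

Moreover $\int_\alpha^\beta J=0$. For a face this says that its boundary closes, and for a vertex it is the equilibrium equation for the second coordinate. Thus $J$ starts at $\mu_\alpha$ and ends at $-\mu_\beta$, and integration gives the formulas.

Along $o$ the function $J$ is also decreasing, with last value $1/x_o+1/(1-x_o)\ge4$. ∎

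**Corollary 6.** *In every rectangulation of $G$, the segment $o$ reaches all inner segments.*

*Proof.* Let $U$ be the set of inner segments that it does not reach. Every junction on a segment of $U$ comes from $U$. By Lemma 5, the total mass of these junctions equals the total mass at the ends of the segments of $U$. Since masses are positive, every such end lies on a segment of $U$. But following lower and right ends always leads to a side of the square. Hence $U$ is empty. ∎

*Remark 7.* The coefficients in Lemma 5 are the transition probabilities of the walk on a T-graph studied by Kenyon and Sheffield [13]. We use only the displayed identities.

## 4. Splitting of cells

### 4.1. Cells and stairs

**Definition 8.** An axis-parallel subsquare $Q=I\times I'$ is a *cell* if no inner segment lies on a line through one of its sides, and the following segments all meet its interior:

- the vertical segments with position in the interior of $I$;
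- the horizontal segments with position in the interior of $I'$.

These segments are the *members* of $Q$.

The restriction to a cell is a rectangulation whose inner segments are the members, clipped to the cell.

**Lemma 9.** *The restriction to a cell $Q$ can be replaced by any equivalent rectangulation without changing the equivalence class of the whole. Nonmembers keep their positions. Every junction $i\to k$ for which $i,k$ are not both members persists at the same end of $i$.*

*Proof.* In both rectangulations of $Q$, the same members meet the top side in the same order. On the strip above $Q$, apply an increasing homeomorphism of $I$ taking their old positions to their new ones. Treat the other three strips in the same way, and leave the four corner regions fixed.

The new interior now fits the exterior. All segments still end in T-junctions and none cross, so the result is a rectangulation. Incidences of tiles with members inside $Q$ are preserved by equivalence. All other incidences, and all junctions outside the interior of $Q$, are preserved by the homeomorphisms. ∎

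**Definition 10.** Let $r$ be a member of $Q$ with a specified *fixed end* lying on a nonmember. A *split with pivot $r$* is the following operation.

Identify $Q$ with $[0,1]^2$, using a symmetry of the square, so that $r$ is vertical and its fixed end points upwards. Replace the restriction by an equivalent diagonal rectangulation in which $r$ has position $1/2$ and all other members have positions in $(0,1/3)\cup(2/3,1)$. The *children* of $Q$ are the cells $[0,1/3]^2$ and $[2/3,1]^2$.

The *stair* of the split is the maximal chain of members
$$r=k_0\to k_1\to\dots\to k_l$$
obtained by following lower ends of vertical segments and right ends of horizontal segments.

The horizontal segments of a stair belong to the lower child. Its vertical segments other than $r$ belong to the upper child. By Lemma 9, all its junctions therefore survive later changes inside the children.

We split in rounds $d=0,1,2,\dots$. Round $0$ splits the unit square with pivot $o$, whose fixed end is the upper one. Each later round splits all children from the preceding round that have members. The cells split in round $d$ have side $3^{-d}$. Their projections to either axis are disjoint, so their splits do not interfere.

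Initially $o$ is *open* and all other inner segments are *closed*. When a closed segment occurs as $k_j$ in a stair, it becomes open for good. We then record

- the current round $\tau(k_j)$;
- its *predecessor* $\pi(k_j)=k_{j-1}$;
- its fixed end, which is its lower or right end in the coordinates of this split.

The fixed end lies on a nonmember of every later cell containing $k_j$. Pivots will always be open. The choice of pivots and diagonal rectangulations is made in Section 5.

**Lemma 11.** *If $k$ is a member of a current cell, $i$ is not, and $i\to k$, then $k$ is open. In particular, every cell with members has an open member.*

*Proof.* The first claim is vacuous initially and is preserved by Lemma 9. Suppose that a split separates two members $i,k$, with $k$ in a child. Then the pivot lies weakly between them. Its upper end lies on a nonmember, so Lemma 3 puts $k$ on the stair. The second claim follows from Corollary 6. ∎

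### 4.2. Balanced splits

Let $H$ be the graph of a rectangulation, with poles $a,b$. Let $r\ne a,b$ be a vertex on its upper boundary.

**Definition 12.** A *pocket* is a connected vertex set $W$ of $H$ which avoids $a,b,r$ and has at most two neighbors outside itself.

**Lemma 13.** *No vertex reached from $r$ by a chain of junctions lies in a pocket.*

*Proof.* Every vertex lies on a directed path from $a$ to $b$. Thus a pocket $W$ has exactly two neighbors $u,u'$, and we may assume $x_u<x_w<x_{u'}$ for all $w\in W$. Let $W^*$ consist of $W$ and the inner faces all of whose edges have an endpoint in $W$.

Suppose that $v\to f$ for a face $f\in W^*$. Then $v$ is neither leftmost nor rightmost on $f$, so $v\in W$.

Suppose that $f\to w$ with $w\in W$. If $f\notin W^*$, its boundary contains both $u$ and $u'$. This is impossible because $w$ is leftmost or rightmost on $f$.

Hence no chain enters $W^*$ from outside. ∎

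**Lemma 14.** *Let $X$ be a set of vertices of $H$, other than the poles, which meets no pocket. Possibly after reflecting $H$ and exchanging $a$ with $b$, there is a bipolar orientation with the following property. If $C$ is the set of endpoints of directed paths starting at $r$, including $r$, then*

1. *at least half of $X$ lies in $C$;*
2. *at least half of $X$ lies outside $C$ or has a neighbor outside $C$.*

*Proof.* This follows from an ear decomposition, given in Appendix A. ∎

Let $\Psi(Q)$ count the members of $Q$, with closed members counted twice.

**Lemma 15.** *After round $0$, every cell $Q$ with members has a split with an open pivot such that both children $Q'$ satisfy*
$$\Psi(Q')\le\tfrac{199}{200}\Psi(Q).$$

*Proof.* Let $m$ be the number of members. It suffices to decrease $\Psi$ by $m/100$ in each child. For $m\le100$ any open pivot does this, so let $m>100$.

Make the restriction to $Q$ diagonal. If an open member has at least $m/100$ members on each side in the diagonal order, use it as pivot. The symmetries preserving the diagonal suffice to turn its fixed end upwards.

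Otherwise at most $0.04m$ members are open, and there is a maximal interval $Z$ of closed members with $|Z|\ge0.96m$. For any segment of $Z$, take a chain from $o$ to it, and consider the last junction $i\to k$ entering $Z$. By Lemma 11, $i$ is a member. By Lemma 3, the open member adjacent to $Z$ on the side of $i$ reaches $k$. So one of the at most two members adjacent to $Z$, say $r$, reaches at least $0.48m$ members within $Q$.

Apply a symmetry making $r$ vertical with its fixed end upwards. Let $H$ be the graph of the restriction, and let $X$ be the set of vertical members reached from $r$ within $Q$. Every reached horizontal member contains an end of a segment of $X$. Hence $3|X|\ge0.48m$.

By Lemma 13 we can apply Lemma 14. Split with pivot $r$, using a diagonal rectangulation of the resulting orientation. The lower child contains no vertex of $C$.

Every vertical member $z$ to the right of $r$ lies in $C$. To see this, take the tile immediately to the left of $z$ where $z$ crosses the diagonal. Since $r$ extends from the diagonal to the top, the left side of this tile is on $r$ or to its right. The claim follows by induction on position.

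Suppose that such a $z$ has a neighbor outside $C$. The corresponding tile passes below $r$, so its upper side has height less than $1/2$. As $z$ continues up to the diagonal, the horizontal segment containing this side ends on $z$. That segment belongs to the lower child, so $z$ is now open by Lemma 11.

For either child, at least $|X|/2\ge0.08m$ elements of $X$ are therefore absent or open. At least $0.04m$ of them were closed before the split. ∎

## 5. Tutte drawings of polynomial resolution

**Theorem 16.** *There is an absolute constant $C$ such that every 3-connected plane graph with $n$ vertices and a triangular outer face has integer edge weights in $[1,n^C]$ with the following property. In the Tutte drawing, any three consecutive vertices of a face span at least $n^{-C}$ times the area of the outer triangle.*

The proof follows Lemma 18. A pivot $r$ receives mass at the junction $\pi(r)\to r$. To pass enough of it to its stair, this junction must be well separated from the fixed end of $r$. We arrange this by making $\pi(r)$ a pivot sufficiently early.

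### 5.1. The choice of pivots

Write $d(k)$ for the round in which $k$ is the pivot. Open members carry nonnegative *priorities*, initially zero. At the end of round $d$ we update them as follows.

1. Discard the priorities of the pivots, and multiply all others by $5/4$.
2. For each pivot $r\ne o$ of this round, add $4^{-(d-\tau(r))}$ to the priority of $\pi(r)$, unless $\pi(r)$ has already been a pivot.

In even rounds $d\ge2$ we use Lemma 15. In odd rounds we make each cell diagonal and take an open weighted median as pivot, so that each child inherits at most half of the total priority.

There are fewer than $3n$ inner segments, and $\Psi$ never increases from a cell to a child. The process therefore ends after $D=O(\log n)$ rounds, when every inner segment has been a pivot.

**Lemma 17.** *Let $r\ne o$ and $t=d(r)-\tau(r)\ge1$. Then $d(\pi(r))\le\tau(r)+20t$.*

*Proof.* Consider a child created in round $d$. A contribution $4^{-j}$ to one of its members comes from a pivot that belonged to its ancestor split in round $d-j$. That ancestor has at most $2^j$ descendants split in round $d$. Thus the child receives new priority at most $\sum_{j\ge1}2^j4^{-j}=1$.

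Let $S_d$ be the largest total priority of a cell at the start of round $d$. Then $S_1=0$ and
$$S_{d+1}\le\tfrac58S_d+1\quad(d\text{ odd}),\qquad S_{d+1}\le\tfrac54S_d+1\quad(d\text{ even}).$$
By induction, $S_d\le11$ for odd $d$ and $S_d\le8$ for even $d$.

The claim is clear if $d(\pi(r))\le d(r)$. Otherwise
$$4^{-t}(5/4)^{d(\pi(r))-d(r)-1}\le11.$$
Since $(5/4)^7>4$ and $(5/4)^{11}>11$, we get $d(\pi(r))-\tau(r)\le8t+11\le20t$. ∎

### 5.2. Transport of mass

From now on, positions and masses refer to the final rectangulation. Every inner segment $k$ contains the center of the cell which it split. The other members of that cell stayed in its outer thirds. Hence
$$\text{the position of }k\text{ differs from that of every other parallel segment by at least }3^{-d(k)}/6. \tag{2}$$

**Lemma 18.** *Every junction of a stair has at least $1/8$ of the mass of its first junction.*

*Proof.* Use the coordinates of the split. The horizontal segments of the stair meet the lower child, so their left ends have $x\le1/3$. The vertical segments after the pivot have upper ends with $q\ge2/3$.

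By Lemma 5, a horizontal step from $x$ to $x'$ retains at least the fraction $(x-\frac13)/(x'-\frac13)$ of the mass. A vertical step from $q$ to $q'$ retains at least $(\frac23-q)/(\frac23-q')$. Therefore
$$\mu\,(x-\tfrac13)(\tfrac23-q)$$
does not decrease along the stair. The factor multiplying $\mu$ is at least $1/18$ at the first junction and at most $4/9$ at every junction. ∎

*Proof of Theorem 16.* For $k\ne o$, let $\mu(k)$ be the mass of $\pi(k)\to k$. We show by induction on $\tau(k)$ that
$$\mu(k)\ge\tfrac12\,3^{-24\tau(k)}. \tag{3}$$
For $\tau(k)=0$ this follows from Lemmas 5 and 18.

Otherwise $k$ was opened by the stair of a pivot $r\ne o$. Put $t=d(r)-\tau(r)$, so that $\tau(k)=\tau(r)+t$. By (2) and Lemma 17, the junction $\pi(r)\to r$ has distance at least $3^{-\tau(r)-20t}/6$ from the fixed end of $r$.

The other end of $r$ is the first junction of its stair. It lies in the cell in which $r$ was opened, as does $\pi(r)\to r$. Their distance is thus at most $3^{-\tau(r)}$. Lemmas 5 and 18 give
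$$\mu(k)\ge\frac18\cdot\frac{3^{-20t}}7\,\mu(r)\ge3^{-24t}\mu(r),$$
which proves (3).

Put $\delta=3^{-D}/6$. By (2), (3) and Lemma 5, both ends of every inner segment $k\ne o$ have mass at least $\frac12\delta\,3^{-24D}$. The lower end of $o$ has mass at least $4$. All widths and heights lie in $[\delta,1]$. Since $D=O(\log n)$, formula (1) bounds all corner areas below by $n^{-O(1)}$, and the weights lie between $n^{-O(1)}$ and $n^{O(1)}$.

It remains to make the weights integers. By the matrix-tree theorem, the barycentric coordinates of a vertex are quotients of homogeneous polynomials of degree $n-3$ in the weights, with nonnegative coefficients. Relative changes of size $\eta\ll1/n$ in the weights therefore move the vertices by $O(n\eta)$. We multiply the weights by a sufficiently large fixed power of $n$ and round. ∎

## 6. Convex polytopes

**Definition 19.** The *resolution* of a 3-polytope is the least distance from a vertex to the plane of a facet not containing it, divided by the diameter.

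**Lemma 20.** *There is an absolute constant $c$ such that every 3-polytope $P$ of diameter one and resolution at least $\rho$, where $\rho\le1/2$, has the following properties.*

(a) *For a suitable origin, its polar has resolution at least $\rho^c$.*

(b) *The unit normals of any three facets at a vertex have determinant at least $\rho^c$ in absolute value.*

(c) *Moving the vertices by at most $\rho^c$ preserves the combinatorial type, provided the vertices of each facet remain coplanar.*

*Proof.* Every edge has length at least $\rho$. Every other vertex has distance at least $\rho$ from its line, since it misses one of the two facets at that edge. The smallest triangle on the vertices of a convex polygon is formed by three consecutive vertices. Hence any three vertices of a facet span area at least $\rho^2/2$.

Adding a vertex off the facet gives a tetrahedron of volume at least $\rho^3/6$ and surface area at most $2$. It contains a ball of radius $\rho^3/4$, whose center we take as origin. The polar then contains the unit ball and lies in the ball of radius $4/\rho^3$.

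For a facet $f$ and a vertex $v\notin f$, the polar vertex $f^\circ$ has distance
$$\frac{1-\langle v,f^\circ\rangle}{|v|}=\frac{|f^\circ|}{|v|}\operatorname{dist}(v,\operatorname{aff}f)\ge\rho$$
from the polar plane of $v$. This proves (a).

The area bound now applies to the facets of the polar, whose planes have distance at least one from the origin. Normalizing the three polar vertices gives (b).

For (c), the area bound shows that each facet remains a strictly convex polygon and that its plane moves by much less than $\rho$ near $P$. It therefore remains a facet of the convex hull. Every edge of these polygons belongs to two of them, so there are no further facets. ∎

**Theorem 21 (Polynomial resolution).** *There is an absolute constant $C$ such that every 3-polytope with $n$ vertices has a realization of resolution at least $n^{-C}$.*

*Proof.* By Euler's formula, the polytope or its dual has a triangular facet, and the dual has fewer than $2n$ vertices. By Lemma 20(a) we may assume that there is a triangular facet.

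Take the drawing of Theorem 16 in a fixed triangle. Its edges have length at least $n^{-O(1)}$, and its face angles lie in $[\theta,\pi-\theta]$ with $\theta\ge n^{-O(1)}$. Let $\Phi$ be its lift from Theorem 26, and let $\ell_f$ be the affine function agreeing with $\Phi$ on the face $f$.

Any two gradients differ by at most $\sum_e\omega_e|e|$. Their area-weighted mean is zero because $\Phi$ vanishes on the boundary. So all gradients, and the diameter of the polytope, are at most $n^{O(1)}$. It suffices to bound vertical distances.

Fix an inner face $f$. On the polytope, $z-\ell_f$ is minimized exactly on the facet $f$, and every other vertex has a neighbor with smaller value. Its least positive value on the vertices is therefore attained at some $v$ adjacent to a vertex $u$ of $f$.

Measure the angles from the two edges of $f$ at $u$ to $uv$, turning away from $f$. Their sum is at most $2\pi-\theta$. The smaller one, $\alpha$, lies in $[\theta,\pi-\theta/2]$ and belongs to an inner edge $e$. If $g$ is the other face at $e$, convexity gives
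$$\Phi(v)-\ell_f(v)\ge\ell_g(v)-\ell_f(v)=\omega_e\,|e|\,|uv|\sin\alpha\ge n^{-O(1)}.$$

It remains to treat the facet $z=0$. Let $v$ be an inner vertex and $f$ a face at $v$. Then $\ell_f\le0$ at all outer vertices, and $\ell_f\le-n^{-O(1)}$ at an outer vertex not on $f$. Every direction makes an angle at most $(\pi-\theta)/2$ with some edge at $v$. Hence $v$ has distance at least $n^{-O(1)}$ from each outer side, and the same bound holds for its barycentric coordinates. It follows that $\Phi(v)=\ell_f(v)\le-n^{-O(1)}$. ∎

### 6.1. Integer coordinates

For simplicial polytopes we can now round the vertices, as Demaine and Schulz [7] do in the stacked case. Larger facets must stay planar. We will instead round their planes so that they meet in lattice points.

**Lemma 22.** *For every $k$ there is a positive integer $K$ such that the following holds for all sufficiently large $N$. Consider at most $k$ functions $\lambda_i(s,t)=a_is+b_it+c_i$ with distinct zero lines, integer coefficients of absolute value at most $N^5$, and $\gcd(a_i,b_i)=1$.*

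*Every axis-parallel square of side $\sqrt N$ in $[-N^2,N^2]^2$ contains an integer point at which $\gcd(\lambda_i,\lambda_j)$ divides $K$ for all $i\ne j$. The point can be chosen off any given $N^{1/4}$ lines.*

*Proof.* This is an elementary sieve, given in Appendix B. ∎

**Theorem 23.** *There is an absolute constant $C$ with the following property. If a 3-polytope has $n$ vertices, each on at most three non-triangular facets, then it has a realization with vertices in $\{0,\dots,n^C\}^3$.*

*Proof.* Take the realization of Theorem 21, with diameter one and containing the origin. After a suitable rotation, all unit facet normals have third coordinate at least $1/(2n)$ in absolute value. Indeed, a random rotation fails for a given facet with probability $1/(2n)$. The facet planes are then
$$z=p_f\cdot\xi+c_f,\qquad \xi\in\mathbb R^2,\quad |p_f|,|c_f|\le2n.$$

Call two non-triangular facets *neighbors* if they share a vertex. By hypothesis this defines a planar graph. Every planar graph has an independent set containing at least $1/24$ of its vertices, all of degree at most $11$. Removing such sets repeatedly and reversing the order gives layers $1,\dots,\Lambda$, with $\Lambda=O(\log n)$. Each facet has no neighbor in its own layer and at most $11$ neighbors in lower layers.

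Let $K$ belong to $k=77$ in Lemma 22, and let $N$ be a large fixed power of $n$.

*Gradients.* In order of layers, we choose distinct points $P_f\in\mathbb Z^2$, no three collinear, with $|P_f-Np_f|\le\sqrt N$. For a vertex $v$ on $f$ and on two lower neighbors $g,h$, let $u_v$ be a primitive integer vector orthogonal to $P_g-P_h$, and put
$$D_v=u_v\cdot(P_f-P_g)\ne0.$$
We require that

1. for each lower neighbor $g$, the gcd of the coordinates of $P_f-P_g$ divides $K$;
2. for distinct such vertices $v,v'$ of $f$, the number $\gcd(D_v,D_{v'})$ divides $K$.

These conditions involve at most $22+55$ affine functions of $P_f$. Functions that are compared have distinct zero lines, because different vertices give different pairs $\{g,h\}$. Functions with the same zero line agree up to sign, and we keep one of them. Lemma 22 supplies $P_f$.

*Offsets.* Let $M$ be a further large power of $n$, and put $B_i=K^{2(\Lambda-i)+1}=n^{O(1)}$. For $f$ in layer $i$ we choose a multiple $C_f$ of $B_i$, and consider the plane $Z=P_f\cdot X+C_f$.

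Let $v,g,h$ be as above. Both $C_g$ and $C_h$ are divisible by $K^2B_i$. By condition 1, the equation
$$(P_g-P_h)\cdot X=C_h-C_g$$
has an integer solution $X_v$ divisible by $KB_i$. All points of $X_v+\mathbb Zu_v$ are solutions. The three planes therefore meet in a lattice point if
$$C_f\equiv\gamma_v\pmod{D_v},\qquad \gamma_v=C_g+(P_g-P_f)\cdot X_v.$$

Each $\gamma_v/B_i$ is divisible by $K$. By condition 2 and the Chinese remainder theorem, the congruences $y\equiv\gamma_v/B_i\pmod{D_v}$ have a common solution. We can choose $C_f=B_iy$ with
$$|C_f-NMc_f|\le B_i\prod_v|D_v|\le n^{O(1)},$$
where the bound does not depend on $M$.

*Vertices.* Substitute $X=M\xi$ and $Z=NMz$. For sufficiently large $M$, the coefficients of the new planes differ from the old ones by $O(N^{-1/2})$.

A vertex on three non-triangular facets is replaced by the intersection of their new planes, which is a lattice point. For a vertex on two, condition 1 and $K\mid C_f-C_g$ show that the new line contains lattice points. Their spacing in $X$ is at most $|P_f-P_g|$, and we take the nearest one. For a vertex on one, we round $X$ and use the plane equation. All other vertices are simply rounded.

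By Lemma 20(b), the displacements in $(\xi,z)$ are smaller than any prescribed fixed power of $1/n$, once the exponents of $N$ and then $M$ are large enough. Lemma 20(c) preserves the combinatorial type. The integer coordinates are $O(NM)$, and a translation makes them nonnegative. ∎

**Corollary 24.** *Simplicial and simple 3-polytopes can be realized on integer grids of polynomial size. In particular, the conjecture of Pak and Wilson [15] holds.*

## 7. Conclusion

Every 3-polytope has a realization of polynomial resolution (Theorem 21). This is best possible up to the exponent, since $n$ points in a set of diameter one include two at distance $O(n^{-1/3})$. Our exponent is large, and we have not tried to optimize it. The main step was the choice of polynomial weights that keep all corners of a Tutte drawing from collapsing (Theorem 16).

We obtained polynomial integer coordinates when at most three non-triangular facets meet at each vertex (Theorem 23). Our rounding does not keep four or more prescribed planes concurrent, so it does not give a polynomial grid for arbitrary 3-polytopes. Theorem 21 shows that a superpolynomial lower bound for that problem cannot come from resolution.

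## Appendix A. Proof of Lemma 14

We adapt the extremal argument for non-separating paths and ears [4, 20], which is closely related to canonical orderings [12].

Let $L$ and $L'$ be the vertices of the upper boundary path before and after $r$, respectively. Call a vertex set $C$ containing $r,b$ *good* if

- its complement $A$ is connected and contains $L$;
- $H[C]$ is connected and $H[C]+rb$ has no cut vertex.

*Good sets come from orientations.* Contract $C$ to a vertex in $H+ab$ and discard loops. The result has no cut vertex, because $A$ is connected and $H+ab$ has none. By Theorem 27 it has a bipolar orientation from $a$ to the contracted vertex. Likewise, $H[C]$ has one from $r$ to $b$. Since $r$ has a neighbor in $L$, these combine to a bipolar orientation of $H$.

The directed paths from $r$ end precisely in $C$. As the upper boundary is directed, it follows also that $L'\subset C$.

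*A chain of good sets.* Put $C_{-1}=\{r,b\}$, and write $A_i$ for the complement of $C_i$. An *ear* of $C_i$ is a path with distinct ends in $C_i$ and interior in $A_i\setminus L$. For $i\ge0$ we require the interior to be nonempty. For $i=-1$, the upper boundary provides an ear.

While an ear exists, choose one, $P$, which maximizes the component $A_{i+1}$ of $H[A_i]-P$ containing $L$. This defines $C_{i+1}$.

The graph $H[C_i\cup P]+rb$ has no cut vertex. The remaining vertices of $C_{i+1}$ have no neighbor in $A_{i+1}$. Since $H+ab$ has no cut vertex, they stay connected to $C_i\cup P$ within $C_{i+1}$ after any one vertex is deleted. Thus $C_{i+1}$ is good.

Put $Y=C_{i+1}\setminus C_i$, and let $T$ consist of the vertices of $Y$ with a neighbor in $A_{i+1}$. Then $T\subset P$. By maximality, every ear of $C_i$ with interior in $Y$ contains all of $T$.

We claim that each component $W$ of $H[Y\setminus T]$ is a pocket. Its neighbors lie in $C_i\cup T$. Suppose that it has three.

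- If two are in $C_i$, there is an ear through $W$ avoiding $T$, so $T$ is empty. For $i\ge0$ this contradicts the connectivity of $A_i$. For $i=-1$ it leaves only two possible neighbors.
- If all three are in $T$, a detour through $W$ bypasses the middle one on $P$.
- Otherwise they are $c\in C_i$ and $z,z'\in T$, where $P$ runs from $u$ through $z$ and then $z'$ to $u'$. If $c\ne u$, follow $P$ from $u$ to $z$ and pass through $W$ to $c$. If $c=u$, pass from $c$ through $W$ to $z'$ and follow $P$ to $u'$.

In the last two cases, the resulting walk contains an ear missing a vertex of $T$. This contradiction proves the claim. Consequently,
$$\text{every vertex of }X\cap(C_{i+1}\setminus C_i)\text{ has a neighbor outside }C_{i+1}. \tag{4}$$

*The two directions cover $X$.* Let $C^+$ be the last set of the chain. It has no ear, so each component of $H-C^+-L$ has at most one neighbor in $C^+$. The reflected construction gives a set $C^-\supset L$ such that each component of $H-C^--L'$ has at most one neighbor in $C^-$.

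Suppose that $z\notin C^+\cup C^-$. Let $W^+,W^-$ be its components in these two graphs, and let $W$ be its component in $H[W^+\cap W^-]$. Every outside neighbor of $W$ lies in
$$C^+\cup L\cup C^-\cup L'=C^+\cup C^-.$$
At most one lies in $C^+$ and at most one in $C^-$. Hence $W$ is a pocket, and $z\notin X$.

After reflection if necessary, $C^+$ contains at least half of $X$. Take the first $i\ge0$ for which $C_i$ does. If $i\ge1$, then (4) shows that the vertices of $X\cap C_i$ without an outside neighbor lie in $C_{i-1}$. There are fewer than $|X|/2$ of them. If $i=0$, there are none, because $r$ has a neighbor in $L$ and $b\notin X$. So $C=C_i$ has both required properties. ∎

## Appendix B. Proof of Lemma 22

For a prime $p$, let $p^*$ be its least power that is at least $2k$. The product $K_1=\prod_p(p^*/p)$ is finite. Every integer divisible by no $p^*$ divides $K_1$.

Let $R\ne0$ be an integer with $|R|\le N^{O(1)}$, and let $\nu=o(\log N)$ be its number of distinct prime factors. For each $p\mid R$, forbid at most $k$ residue classes modulo $p^*$. By inclusion–exclusion, an interval of length $\sqrt N$ contains at least
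$$2^{-\nu}\sqrt N-(k+1)^\nu>N^{1/3}$$
allowed integers, for large $N$. We use this twice.

First we choose $t$. Let $R$ be the product of the nonzero $a_i$ and of the constants $b_i\lambda_i-b_j\lambda_j$ for pairs with $a_i=a_j=0$. These constants are nonzero because the zero lines are distinct. For $p\mid R$ and $p\nmid b_i$, forbid $p^*\mid b_it+c_i$. For every allowed $t$,
$$g_i:=\gcd(a_i,b_it+c_i)\ \text{ divides }K_1\quad\text{if }a_i\ne0,$$
and $\gcd(\lambda_i,\lambda_j)$ divides $K_1$ if $a_i=a_j=0$.

For every other pair, $a_i\lambda_j-a_j\lambda_i$ is an affine function of $t$ alone and is not identically zero. Choose an allowed $t$ avoiding the zeros of these functions and the given horizontal lines.

Now let $R$ be the product of their values. For $p\mid R$ and $a_i\ne0$, forbid those $s$ with $p^*\mid\lambda_i/g_i$. This excludes at most one class for each $i$, since the two coefficients of $\lambda_i/g_i$ are coprime. Choose an allowed $s$ avoiding the remaining lines.

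If $a_i\ne0$, then $\gcd(\lambda_i,\lambda_j)$ divides both $R$ and $\lambda_i$, so it divides $g_iK_1$. The lemma follows with $K=K_1^2$. ∎

## Appendix C. Classical Theorems

**Theorem 25 (Tutte [20]; weighted form in [17]).** *Let $G$ be a 3-connected plane graph whose outer face is fixed as a triangle, and let $\omega_e>0$ be edge weights. The equations*
$$\sum_{u\sim v}\omega_{uv}(u-v)=0\qquad(v\text{ inner})$$
*have a unique solution, the* Tutte drawing. *It is a straight-line embedding of $G$ with strictly convex faces.*

**Theorem 26 (Maxwell–Cremona; see [11, 17]).** *For such a drawing there is a convex function $\Phi$ on the outer triangle which vanishes on its boundary and is affine on every face. Across an inner edge $e$, its gradient jumps by a vector perpendicular to $e$ of length $\omega_e|e|$. The set $\{(\xi,z):\Phi(\xi)\le z\le0\}$ is a polytope with graph $G$.*

**Theorem 27 (Bipolar orientations).**

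(a) *A connected loopless multigraph $H$ has a bipolar orientation from $a$ to $b$ if and only if $H+ab$ has no cut vertex* [14].

(b) *If $H$ is plane with $a,b$ on the outer face, then in every such orientation the upper and lower boundary paths are directed from $a$ to $b$. Each inner face is bounded by two directed paths with common ends and disjoint interiors. See* [9].

(c) *Every rectangulation defines a plane bipolar orientation as in Section 3.1, and every plane bipolar orientation arises from a diagonal rectangulation. See* [19] *for the representation by rectangles and* [1, Proposition 2] *for its diagonal form.*
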